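\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}

\begin{document}

\title{Isometry extension and uniqueness for smooth stationary black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth, regular, stationary vacuum black hole is shown to be a Kerr black hole whenever it has no trapped null geodesic orthogonal to the stationary Killing field. This proves a conjecture of Alexakis, Ionescu and Klainerman. No analyticity, smallness or closeness to Kerr is assumed. The rotational symmetry of the horizon is extended into the exterior by unique continuation, using a continuity argument in the space of null geodesics.
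\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the extension of symmetries from the horizon of a stationary black hole into its exterior. Let $(M,g)$ be a $C^{\infty}$ time-oriented Lorentzian 4-manifold with
\begin{equation}\label{vac}
Ric_{g}=0,
\end{equation}
and let $T$ be a Killing field on $M$. An open set $\cD\subset M$ will be called a {\it stationary exterior} if there is a connected embedded spacelike hypersurface with boundary, $\bar\Sigma=\Sigma\cup\partial\Sigma$, with the following properties.

\begin{itemize}
\item[(A)] The flow of $T$ defines a diffeomorphism $\R\times\Sigma\to\cD$, and $T$ is timelike on $\Sigma$ outside a compact subset of $\bar\Sigma$.
\item[(B)] The boundary $\partial\Sigma$ is a finite union of 2-spheres. Each of them is the transverse intersection of two smooth non-expanding null hypersurfaces to which $T$ is tangent.
\end{itemize}

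The spheres in (B) are the bifurcation spheres of the horizon. We call $\cD$ a {\it regular black hole exterior} if in addition:

\begin{itemize}
\item[(C)] $\bar\Sigma$ is diffeomorphic to $\{x\in\R^{3}:|x|\geq1\}$. The end $M_{ext}=\R\times\{|x|>R\}$, on which $T=\partial_{t}$, is asymptotically flat: $g$ differs from the Minkowski metric by $O(|x|^{-1})$, each derivative gaining a power of $|x|^{-1}$, and
\begin{equation}\label{mass}
g(T,T)=-1+2m|x|^{-1}+O(|x|^{-2}),\qquad m>0.
\end{equation}
Moreover $\cD=I^{+}(M_{ext})\cap I^{-}(M_{ext})$, and $\cD$ is globally hyperbolic.
\end{itemize}

This is the setting of \cite{IK1}, \cite{AIK2}, \cite{AIK3}, with the slice taken to be a cross-section of the flow of $T$.

By a {\it ray} we mean a future directed null geodesic $\gamma$, inextendible in $\cD$, such that
\begin{equation}\label{zero}
g(\dot\gamma,T)=0.
\end{equation}
A ray is {\it trapped} if its projection to $\cD/T\simeq\Sigma$ lies in a compact subset of $\Sigma$. In particular a trapped ray stays away from the horizon in both time directions. Rays exist only in the ergoregion $\{g(T,T)\geq0\}$. No assumption will be made on null geodesics which do not satisfy \eqref{zero}.

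Alexakis, Ionescu and Klainerman \cite{AIK1} proved that near each bifurcation sphere there is a Killing field $K$ tangent to the generators of the horizon, the Hawking field. The first result extends $K$ to the whole exterior.

\begin{theorem}\label{t1}
Let $\cD$ be a stationary exterior without trapped rays. Then $g$ is real-analytic on $\cD$. If $\cD$ is simply connected, the Hawking field of each bifurcation sphere extends to a Killing field on $\cD$ commuting with $T$.
\end{theorem}

The main application is the following uniqueness theorem.

\begin{theorem}\label{t2}
Let $\cD$ be a regular black hole exterior without trapped rays. Then $(\cD,g)$ is isometric to the domain of outer communications of a Kerr metric with $|a|<m$.
\end{theorem}

Theorem \ref{t2} was conjectured by Alexakis, Ionescu and Klainerman; see the survey \cite{IK3}. The Kerr metrics with $|a|<m$ have no trapped rays, cf.~\S 5, so the condition characterizes them. The theorem does not settle the unconditional uniqueness problem for smooth black holes. It reduces that problem to the exclusion of trapped rays.

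\medskip

For real-analytic space-times, the uniqueness of Kerr goes back to Hawking \cite{H}, Carter \cite{Ca2} and Robinson \cite{Ro}; a complete proof is given by Chru\'sciel and Costa \cite{CC}. Analyticity serves there to produce a second Killing field. It follows from \eqref{vac} where $T$ is timelike, but not in the ergoregion. For smooth rotating black holes, the earlier results known to us require either an identity or a smallness condition. Ionescu and Klainerman \cite{IK1} assume a scalar identity on the bifurcation sphere. In \cite{AIK2} the Mars-Simon tensor is assumed small, so that the metric is close to Kerr, and in \cite{AIK3} the field $T$ is assumed small on the bifurcation sphere. In each case the hypothesis is used to construct a foliation of the exterior across whose leaves unique continuation holds.

\medskip

Our starting point is the method of Anderson \cite[Prop.~5.1]{An} for Riemannian Einstein metrics. A symmetry of the Cauchy data is carried across a boundary by a Carleman estimate, in a gauge which preserves those data, and is then spread by analytic continuation. Chru\'sciel and Delay \cite{CD} developed this for stationary metrics with $T$ timelike. Only this local mechanism is used here; for the global extension problem at conformal infinity, see the recent counterexamples of Delay \cite{De}.

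In the ergoregion, the Carleman estimate is available only for hypersurfaces which are convex along the rays tangent to them, and the difficulty is to find such hypersurfaces. We obtain them as envelopes of rays along which the symmetry is already known. An envelope is convex along the rays which form it. There is just one other tangent direction to be checked, and convexity in that direction follows from the symmetry on the known side.

Local extension is discussed in \S 2, and the space of rays is constructed in \S 3. Theorems \ref{t1} and \ref{t2} are proved in \S 4 and \S 5.

\section{Cauchy Data and Convexity.}

Throughout the paper, $f=g(T,T)$. Null and spacelike vectors are understood to be non-zero. We identify vectors with 1-forms, and skew endomorphisms with 2-forms, by means of $g$. If $Y$ is a Killing field, the pair $(J,B)=(Y,\nabla Y)$ satisfies the linear equations of {\it Killing transport}
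\begin{equation}\label{kt}
\nabla_{\dot c}J=B\dot c,\qquad \nabla_{\dot c}B=R(\dot c,J)
\end{equation}
along any curve $c$.

Let $\cA\subset\cD$ be the set of points near which $g$ is real-analytic in some chart. It is open and $T$-invariant. Such charts are analytically related, as one sees by passing to normal coordinates. We use two classical facts.

\begin{itemize}
\item[(F1)] A vacuum metric is real-analytic near any point at which some local Killing field is timelike \cite{MzH}. In particular $\{f<0\}\subset\cA$.
\item[(F2)] In a real-analytic Lorentzian manifold, Killing fields are analytic, and a germ of a Killing field can be continued along every path. On a simply connected domain it extends to a unique Killing field \cite{No}, \cite{Ch}.
\end{itemize}

Thus the task is to enlarge $\cA$, by carrying Killing fields across its boundary. On $T$-invariant functions the wave operator is elliptic where $f<0$ and hyperbolic where $f>0$. In the first region every hypersurface is admissible for unique continuation, as in \cite{An}. Elsewhere one needs the following condition, introduced in \cite{IK1}.

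Let $u$ be a smooth function near $x\in\cD$, with $Tu=0$, $u(x)=0$ and $\nabla u(x)$ spacelike. We say that $u$ is {\it admissible at} $x$ if
\begin{equation}\label{conv}
\nabla^{2}u(X,X)<0\quad\text{for all null } X\in T_{x}M \text{ with } g(X,T)=0,\ Xu=0.
\end{equation}
This says that rays tangent to $\{u=0\}$ at $x$ bend into $\{u<0\}$.

\begin{proposition}\label{ext}
Let $u$ be admissible at $x$, and let $Z$ be a Killing field commuting with $T$, defined on the part of a neighborhood of $x$ where $u<0$. Then $Z$ extends to a Killing field near $x$.
\end{proposition}

Results of this kind, and the coupling of wave and transport equations used to prove them, are due to Alexakis, Ionescu and Klainerman \cite{Al}, \cite{AIK2}, \cite{IK2}. We include a proof of the form needed here.

\begin{proof}
Choose coordinates $(t,s,y^{1},y^{2})$ on a small cube centered at $x$, with $T=\partial_{t}$ and $s=u$. Let $\theta$ be a $t$-independent orthonormal coframe, $\omega$ its connection form, and $R$ the array of frame components of the curvature. Given a vector field $Z$ and an $\mathfrak{so}(1,3)$-valued function $\mu$, let $(\alpha,\beta,W)$ be the first variation of $(\theta,\omega,R)$ under the flow of $Z$ combined with the frame rotation generated by $\mu$. Thus
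$$\alpha={\mathcal L}_{Z}\theta+\mu\theta,\qquad \beta={\mathcal L}_{Z}\omega+[\mu,\omega]-d\mu.$$
On $\{s<0\}$ the given field $Z$ is Killing, so there is a unique $\mu$ with $\alpha=0$. Then also $\beta=0$ and $W=0$ there. The gauge conditions
\begin{equation}\label{gauge}
\alpha(\partial_{s})=0,\qquad\beta(\partial_{s})=0
\end{equation}
form a linear system of ODE's in $s$ for $(Z,\mu)$. Solving it extends $(Z,\mu)$ smoothly to the cube, independently of $t$.

The linearized structure equations are
$$d\alpha+\beta\wedge\theta+\omega\wedge\alpha=0,\qquad
d\beta+\omega\wedge\beta+\beta\wedge\omega=\tfrac12W_{cd}\,\theta^{c}\wedge\theta^{d}+R_{cd}\,\alpha^{c}\wedge\theta^{d}.$$
Contracting with $\partial_{s}$ and using \eqref{gauge} expresses $\partial_{s}(\alpha,\beta)$ linearly in terms of $(\alpha,\beta,W)$, with smooth coefficients. Next, \eqref{vac} implies $\Box Rm=Rm*Rm$. Written in a frame, this equation contains two derivatives of $R$ and at most one derivative of $\theta$ and $\omega$. It is invariant under diffeomorphisms and frame rotations, so $(\alpha,\beta,W)$ satisfies its linearization. Setting $U=(\alpha,\beta,\partial\alpha,\partial\beta)$, we obtain
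\begin{equation}\label{sys}
|PW|+|\partial_{s}U|\leq C(|W|+|\partial W|+|U|).
\end{equation}
Here $P=g^{ij}\partial_{i}\partial_{j}$ acts componentwise in the three variables $(s,y^{1},y^{2})$.

The symbol $p$ of $P$ is real, and $p(du)\neq0$ at the origin. Covectors in these three variables correspond to vectors $X$ orthogonal to $T$, and $H_{p}u=2Xu$, $H_{p}^{2}u=4\nabla^{2}u(X,X)$. Hence \eqref{conv} is H\"ormander's pseudoconvexity condition for real covectors. His condition for complex covectors is empty, since a real quadratic polynomial has no non-real double root. By \cite[\S\S 28.2--28.3]{Ho}, there is a smooth function $\phi$ near $0$ with $\phi(0)=0$, $d\phi(0)=-ds$ and $\phi<0$ on $\{s\geq0\}\setminus\{0\}$, such that
$$\tau^{3}\|e^{\tau\phi}v\|^{2}+\tau\|e^{\tau\phi}\partial v\|^{2}\leq C\|e^{\tau\phi}Pv\|^{2}$$
for all large $\tau$ and all smooth $v$ supported near $0$. The norms are $L^{2}$ norms. Since $\partial_{s}\phi\neq0$, an integration by parts also gives $\tau^{2}\|e^{\tau\phi}v\|^{2}\leq C\|e^{\tau\phi}\partial_{s}v\|^{2}$.

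Apply these estimates to $\chi W$ and $\chi U$, where $\chi$ is a cutoff equal to 1 near $0$. For large $\tau$ the right side of \eqref{sys} is absorbed. The terms containing derivatives of $\chi$ are supported where $\phi\leq-\delta$, for some $\delta>0$, because $W$ and $U$ vanish for $s<0$. Letting $\tau\to\infty$ gives $U=0$ near $0$. Thus $\alpha=0$, and $Z$ is Killing near $x$.
\end{proof}

The usual way to apply Proposition \ref{ext} is to sweep out the ergoregion by the level sets of one admissible function. The absence of trapped rays does not directly provide such a function, since it is a condition on phase space. For geodesics on a Riemannian surface, a related gap was bridged by curve shortening in \cite{BGL}. Here the orbit space has dimension three, and there is no quotient surface until the second Killing field has been extended. We therefore construct admissible functions one point at a time.

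\section{The Horizon and the Space of Rays.}

Let $\cD$ be a stationary exterior, and let $S$ be a component of $\partial\Sigma$. By \cite[Thm.~1.1]{AIK1}, conditions \eqref{vac} and (B) imply that there is a non-trivial Killing field $K$ on a neighborhood of $S$ in $M$, tangent to the generators of both null hypersurfaces. We first record its consequences.

\begin{lemma}\label{collar}
There is a $T$-invariant open set $\cC\simeq S\times(0,r_{0})\times\R$ in $\cD$, with second coordinate $r$, such that the sets $\Sigma\cap\{r<\varepsilon\}$ form a basis of deleted neighborhoods of $S$ in $\bar\Sigma$, and the following hold.
\begin{itemize}
\item[(i)] $K$ extends to a timelike Killing field on $\cC$, with $[K,T]=0$ and $Kr=Tr=0$. Either $T=\kappa K$, or
\begin{equation}\label{rot}
T=\kappa K+\Omega Z,
\end{equation}
where $Z$ generates an isometric circle action on $\cC$. Here $\kappa$ and $\Omega$ are non-zero constants.
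\item[(ii)] $\nabla^{2}r(X,X)<0$ for every null vector $X$ on $\cC$ with $Xr=0$.
\item[(iii)] In case \eqref{rot}, $T\wedge Z\wedge dT=T\wedge Z\wedge dZ=0$.
\item[(iv)] In case \eqref{rot}, every germ of a Killing field on $\cC$ commuting with $T$ is a constant linear combination of $K$ and $Z$.
\end{itemize}
\end{lemma}

We call $\cC$ the {\it collar} of $S$, and say it is {\it rotating} in case \eqref{rot}. By (F1), $\cC\subset\cA$.

\begin{proof}
Identify a neighborhood of $S$ with a neighborhood of the zero section in the normal bundle $NS$, by the exponential map. Killing fields tangent to $S$ then generate linear bundle maps. The field $K$ vanishes on $S$. By \eqref{kt}, $\nabla K$ is parallel along $S$, and it annihilates $TS$. After normalization, $K$ is therefore the generator of the boosts of the fibers. In particular it commutes with $T$. If $T$ vanishes on $S$, the same reasoning gives $T=\kappa K$.

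Otherwise $T|_{S}$ is a non-trivial Killing field on a 2-sphere, so its flow is periodic, with period $2\pi/\Omega$ say. The period map acts on $NS$ by a boost, which is constant since it preserves the normal connection. Hence $Z=\Omega^{-1}(T-\kappa K)$ is $2\pi$-periodic for some constant $\kappa$. In both cases $\kappa\neq0$, since by (A) the field $T$ has no zeros or closed orbits in $\cD$.

For small $r_{0}$, boost invariance extends the metric from a neighborhood of the zero section to the tube
\begin{equation}\label{tube}
\cT=\{w\in NS:|g(w,w)|<r_{0}^{2}\},
\end{equation}
on which $K$ and $T$ are complete Killing fields. Let $n$ be the unit normal of $S$ pointing into $\Sigma$, and let $n'$ be the future unit normal of $\bar\Sigma$. Define $\cC\subset\cT$ to be the wedge
$$w=r(\cosh\tau\,n+\sinh\tau\,n'),\qquad 0<r<r_{0},\quad \tau\in\R.$$
Near $S$, the slice $\Sigma$ is the graph in $\cC$ of a bounded function $\tau$ on $S\times(0,r_{0})$. Along an orbit of $T$ one has $\tau=\kappa t+O(1)$. By (A), all crossings of the graph are transverse, and so have the same direction. Each orbit thus meets the graph exactly once, and the flow of $T$ identifies $\cC$ isometrically with an open subset of $\cD$. On $\{\tau=0\}$ one has $g(K,K)=-r^{2}+O(r^{3})$. Decreasing $r_{0}$ and using boost invariance gives (i).

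For (ii), it again suffices to work on $\{\tau=0\}$. The function $r^{2}=g(w,w)$ is smooth on $\cT$, and its Hessian on $S$ is $2g(X^{\perp},X^{\perp})$, where $X^{\perp}$ is the component normal to $S$. As $r\to0$, any limit of normalized null vectors with $Xr=0$ is a null vector orthogonal to $n$. Its normal component is a non-zero multiple of $n'$, so the Hessian is negative on it. By compactness, (ii) holds for small $r_{0}$.

For commuting Killing fields in vacuum, the functions $*(K\wedge Z\wedge dK)$ and $*(K\wedge Z\wedge dZ)$ are constant \cite[\S 7.1]{Wa}. They vanish on $S$, which gives (iii).

Finally, a germ $Y$ as in (iv) extends to $\cC$ by (F2), and still commutes with $T$. Let $o\in S$ be a zero of $T$. By \eqref{kt}, the pair $(Y,\nabla Y)$ has a limit $(Y_{o},B_{o})$ along the geodesic from $o$ in the direction $n$. The identity $\nabla_{Y}T=\nabla_{T}Y$ and its derivative give
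$$\nabla_{Y_{o}}T=0,\qquad [\nabla T(o),B_{o}]=0.$$
Now $\nabla T(o)$ is the sum of a non-zero boost of $N_{o}S$ and a non-zero rotation of $T_{o}S$. Hence $Y_{o}=0$, and $B_{o}$ is a combination of $\nabla K(o)$ and $\nabla Z(o)$. Uniqueness for \eqref{kt} gives (iv).
\end{proof}

We take the collars of the different spheres to be disjoint, with the same $r_{0}$. From here to the end of \S 4, assume that $\cD$ has no trapped rays. Let
$$\cP=\{X\in T\cD: X\text{ is future null},\ g(X,T)=0\},$$
with projection $\pi:\cP\to\cD$. The image of $\pi$ is $\{f\geq0\}$. Over $\{f>0\}$, $\cP$ is a smooth bundle whose fibers are cones over circles. The group $\R\times\R_{+}$ acts on $\cP$ by the flow of $T$ and by scaling, and the quotient maps properly to $\Sigma$.

\begin{lemma}\label{ends}
The gradient $\nabla f$ is spacelike on $\{f=0\}$, and $\cP$ is a smooth 6-manifold. Each end of each ray lies in a rotating collar, and along it $r$ tends to $0$ with non-zero derivative.
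\end{lemma}

\begin{proof}
Suppose $f(x)=0$. The vector $\nabla f=-2\nabla_{T}T$ is orthogonal to the null vector $T$. If it were a multiple of $T$, the orbit of $x$ would be a reparametrized trapped ray. So it is spacelike.

Near $x$, choose a $T$-invariant null field $\ell$ with $g(\ell,T)=-1$, and a $T$-invariant orthonormal frame $e_{1},e_{2}$ of $\{T,\ell\}^{\perp}$. The null vectors orthogonal to $T$, with direction near that of $T(x)$, are the multiples of
\begin{equation}\label{chart}
T+f\ell+\xi_{1}e_{1}+\xi_{2}e_{2},\qquad \xi_{1}^{2}+\xi_{2}^{2}=f.
\end{equation}
Since $df\neq0$, this shows that $\cP$ is smooth.

Parametrize the rays by arc length in a $T$-invariant Riemannian metric. This gives a local flow on $\cP/(\R\times\R_{+})$. If a half-orbit stayed in a compact set, its limit set would contain a complete orbit, which would be a trapped ray. By (A), the complement in $\{f\geq0\}$ of the sets $\{r<\varepsilon\}$ is compact modulo $T$. Thus every half-ray reaches arbitrarily small values of $r$. By Lemma \ref{collar}(ii), once $r$ has negative derivative along a null geodesic in a collar, the derivative remains negative. This applies in either time direction. A non-rotating collar meets no ray, since $T$ is timelike there.
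\end{proof}

Let $\cR$ be the set of affinely parametrized rays, modulo translation of the parameter, and let $q:\cP\to\cR$ be the natural map. Let $\cP_{out}$ be the set of $X\in\cP$ based in a collar with $Xr>0$. By the last proof, the tangent vectors of each ray lie in $\cP_{out}$ exactly on a non-empty initial interval, on which $r$ increases from $0$. Hence $\cR$ is the increasing union, as $\varepsilon\to0$, of the transversals
$$\cR_{\varepsilon}=\cP_{out}\cap\{r=\varepsilon\},$$
and the inclusions between these are open embeddings. This makes $\cR$ a 5-manifold and $q$ a submersion.

The circle actions on the rotating collars preserve each $\cR_{\varepsilon}$ and commute with the inclusions. They therefore define a circle action $\gamma\mapsto\gamma^{\vartheta}$ on $\cR$: one rotates the initial part of $\gamma$, and continues the result as a geodesic. No symmetry outside the collars is needed for this. Altogether, the abelian group
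$$\Gamma=\R\times\R_{+}\times S^{1}$$
acts on $\cR$. Since $K$ is timelike, \eqref{rot} gives
\begin{equation}\label{Lcollar}
g(Z,X)=-\kappa\,\Omega^{-1}g(K,X)\neq0
\end{equation}
for all $X\in\cP$ based in a collar. In particular $T$ and $Z$ are independent at the base point, so the three generators of $\Gamma$ are independent everywhere on $\cR$.

On $\cP$, let $\Xi$ be the geodesic spray and $\widetilde T$ the natural lift of $T$. The natural lift of $Z$ to $\cP_{out}$ commutes with $\Xi$. It extends uniquely to a smooth vector field $\widetilde Z$ on $\cP$ commuting with $\Xi$. This field is invariant under $\R\times\R_{+}$, and projects under $q$ to the generator of the circle action.

Similarly, solve \eqref{kt} along each ray, with $(J,B)=(Z,\nabla Z)$ on the initial interval. This defines a vector $J(X)$ and a skew endomorphism $B(X)$ at $\pi(X)$. Both depend smoothly on $X\in\cP$ and are invariant under $\R\times\R_{+}$. One has $J=\pi_{*}\widetilde Z$, since along a ray both sides are Jacobi fields and they agree initially. As $B$ is skew, $g(J,X)$ is constant along rays. So by \eqref{Lcollar},
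\begin{equation}\label{L}
g(J(X),X)\neq0\quad\text{for all }X\in\cP.
\end{equation}
Since $g(T,X)=0$, it follows that
$$\Pi(X)={\rm span}\{T,J(X)\}$$
is always a 2-plane.

\section{Proof of Theorem \ref{t1}.}

Define
$$\cG=\{\gamma\in\cR:\gamma^{\vartheta}\subset\cA\text{ for all }\vartheta\in S^{1}\}.$$
This set is $\Gamma$-invariant. We will show that $\cG=\cR$, by means of four Lemmas.

\begin{lemma}\label{open}
The set $\cG$ is open, and meets every component of $\cR$.
\end{lemma}

\begin{proof}
Suppose $\gamma\subset\cA$. Choose a compact segment of $\gamma$ which starts in a collar with $\dot r>0$ and ends in a collar with $\dot r<0$. Nearby rays have such a segment contained in $\cA$, and outside it they remain in the collars. Hence $\{\gamma:\gamma\subset\cA\}$ is open. Since $S^{1}$ is compact, so is $\cG$.

Given any ray, let $X$ be one of its tangent vectors in $\cP_{out}$. The plane $\Pi(X)$ contains $K$, so $\Pi(X)^{\perp}$ is spacelike. Write $X=v+e$, with $v\in\Pi(X)$ and $e\in\Pi(X)^{\perp}$. Rotating $e$ in $\Pi(X)^{\perp}$ moves $X$ continuously in $\cP$. Since $dr(v)=0$, one reaches a vector $X'$ with $X'r=0$. By Lemma \ref{collar}(ii), the ray of $X'$ lies entirely in the collar. So do its rotations, and therefore $q(X')\in\cG$.
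\end{proof}

For $X\in q^{-1}(\cG)$, use (F2) to continue $Z$ along the ray of $X$, starting from its initial interval. This gives a germ $Z_{X}$ of a Killing field at $\pi(X)$, with
\begin{equation}\label{germ}
(Z_{X},\nabla Z_{X})=(J(X),B(X))\quad\text{at }\pi(X).
\end{equation}
The continuation uses a finite chain of neighborhoods, which also serves for nearby rays. Thus $Z_{X}$ is {\it locally constant} in $X$: for $X'$ near $X$, $Z_{X'}$ is the germ at $\pi(X')$ of the same local Killing field.

The identity $[T,Z]=0$ and those of Lemma \ref{collar}(iii) persist under analytic continuation. By continuity, on the closure $\overline{q^{-1}(\cG)}=q^{-1}(\bar\cG)$ one has
$$BT=\nabla_{J}T,\qquad T\wedge J\wedge\nabla T=T\wedge J\wedge B=0.$$
The first identity gives $g(BT,J)=0$ and $g(\nabla_{J}T,T)=0$, by skew symmetry. The others say that $\nabla T$ and $B$ vanish on the common kernel of the 1-forms $T$ and $J$. Hence, on $q^{-1}(\bar\cG)$,
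\begin{equation}\label{circ}
\text{the 2-forms }\nabla T\text{ and }B\text{ vanish on }\Pi\times\Pi\text{ and on }\Pi^{\perp}\times\Pi^{\perp}.
\end{equation}

The next Lemma adapts Carter's observation \cite{Ca1} that null orbits of an orthogonally transitive abelian group give rise to Killing horizons.

\begin{lemma}\label{timelike}
For every $X\in q^{-1}(\bar\cG)$, the plane $\Pi(X)$ contains a timelike vector.
\end{lemma}

\begin{proof}
If $X$ is based in a collar, then $\Pi(X)={\rm span}\{K,Z\}$, by Lemma \ref{collar}(iv) and continuity, and the claim holds. Since every ray starts in a collar, it suffices to show that the set
$$\cQ=\{X\in q^{-1}(\bar\cG):g|_{\Pi(X)}\text{ is degenerate}\}$$
is empty. This set is closed and has no points over the collars, so it is compact modulo $\R\times\R_{+}$.

For constants $a,b$, put $Y=aT+bJ$ and $\widetilde Y=a\widetilde T+b\widetilde Z$, so that $\pi_{*}\widetilde Y=Y$. On $q^{-1}(\cG)$, $J$ is locally a Killing field commuting with $T$. Hence $\widetilde Y$ annihilates $g(T,T)$, $g(T,J)$ and $g(J,J)$, and
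\begin{equation}\label{acc}
\nabla_{\widetilde Y}Y=(a\nabla T+bB)Y
\end{equation}
for the pulled back connection. These identities extend by continuity to $q^{-1}(\bar\cG)$, which is invariant under the flow of $\widetilde Y$. It follows that $\cQ$ is invariant under this flow. The flow is complete on $\cQ$, by compactness modulo $\R\times\R_{+}$.

Suppose $X\in\cQ$, and choose $a,b$ so that $Y$ spans $\Pi\cap\Pi^{\perp}$ at $X$. This remains true along the integral curve of $\widetilde Y$ through $X$, since the three inner products are constant on it. Its projection $c:\R\to\cD$ is therefore a null curve orthogonal to $T$, with $\dot c=Y$. By \eqref{acc} and \eqref{circ}, $\nabla_{\dot c}\dot c$ is orthogonal to both $\Pi$ and $\Pi^{\perp}$, and so is a multiple of $\dot c$. Thus $c$ is a reparametrized null geodesic.

The curve $c$ stays in a compact set modulo $T$. Its speed in a $T$-invariant Riemannian metric is bounded below, so it has infinite length in both directions and is inextendible. Up to orientation it is a trapped ray, a contradiction.
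\end{proof}

Call $\gamma\in\cR$ {\it accessible} if there is a smooth function $\rho$ near $\gamma$, annihilated by the generators of $\Gamma$, such that
\begin{equation}\label{acce}
\rho(\gamma)=0,\qquad d\rho(\gamma)\neq0,\qquad\{\rho>0\}\subset\cG.
\end{equation}
An accessible ray belongs to $\bar\cG$. We will show that each of its points lies in $\cA$.

Fix such a ray, and put $x=\gamma(0)$, $X=\dot\gamma(0)$. We write $\rho$ also for $\rho\circ q$. This function is invariant under scaling, has $d\rho\neq0$ at $X$, and satisfies
\begin{equation}\label{inv}
\Xi\rho=\widetilde T\rho=\widetilde Z\rho=0.
\end{equation}
By Lemma \ref{timelike} and (F1), to prove $x\in\cA$ it is enough to find a Killing field near $x$ whose value at $x$ is $J(X)$.

The model for the construction is elementary. The lines $y=a+bx$ in the plane with $a<-b^{2}$ cover the region $y<x^{2}/4$, and the complement of this region is strictly convex.

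\begin{lemma}\label{inside}
If $\gamma$ is accessible and $f(x)>0$, then $x\in\cA$.
\end{lemma}

\begin{proof}
If $d\rho$ is non-zero on the tangent space at $X$ of the fiber $\pi^{-1}(x)$, then $\rho>0$ somewhere on this fiber. So $x$ lies on a ray in $\cG$, and there is nothing more to prove. Otherwise, since $\pi$ is a submersion at $X$,
$$d\rho(X)=\pi^{*}\nu$$
for some non-zero $\nu\in T_{x}^{*}M$. By \eqref{inv}, $\nu$ annihilates $X$ and $\Pi=\Pi(X)$.

By Lemma \ref{timelike}, we may write $X=v+e$ with $v\in\Pi$ and $e\in\Pi^{\perp}$. The vector $v$ is orthogonal to the spacelike vector $T$ in the Lorentzian plane $\Pi$. Since $X$ is null, $v$ is timelike and $e$ is spacelike. Hence $\ker\nu=\Pi\oplus\R e$, and $\nu$ is spacelike. The null vectors in $\ker\nu\cap T^{\perp}$ are the multiples of
\begin{equation}\label{two}
X=v+e\quad\text{and}\quad X^{-}=v-e.
\end{equation}

We first construct a curve $X_{\lambda}\in\cP$ with $X_{0}=X$, $\pi(X_{\lambda})=\gamma(\lambda)$ and
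\begin{equation}\label{bend}
\rho(X_{\lambda})=c\lambda^{2}+O(\lambda^{3}),\qquad c>0.
\end{equation}
Let $V$ be a vector field on $\cP$ near $X$, tangent to the fibers of $\pi$ and transverse to the scaling direction. Its value at $X$ is a vector $V_{0}\in T_{x}M$ orthogonal to $T$ and $X$, and $T,X,V_{0}$ span $X^{\perp}$. If $\nu(V_{0})=0$, then $\ker\nu=X^{\perp}$. This contradicts \eqref{L}, since $\nu(J)=0$. So $\nu(V_{0})\neq0$.

Let $\psi_{\alpha}$ be the flow of $V$, and set $h(\lambda,\alpha)=\rho(\psi_{\alpha}(\dot\gamma(\lambda)))$. Then $h(\lambda,0)=0$ and $h_{\alpha}(0,0)=0$. Since $\Xi\rho=0$ and $\pi_{*}[\Xi,V]=-V_{0}$ at $X$,
$$h_{\lambda\alpha}(0,0)=\Xi V\rho=[\Xi,V]\rho=-\nu(V_{0})\neq0.$$
Therefore
$$h(\lambda,\varepsilon\lambda)=\big(\varepsilon h_{\lambda\alpha}(0,0)+\tfrac12\varepsilon^{2}h_{\alpha\alpha}(0,0)\big)\lambda^{2}+O(\lambda^{3}).$$
For small $\varepsilon$ of the appropriate sign, $X_{\lambda}=\psi_{\varepsilon\lambda}(\dot\gamma(\lambda))$ satisfies \eqref{bend}.

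Since $X\notin\Pi$, there is a small surface in $\cP$ containing this curve, whose tangent plane at $X$ projects onto a complement of $\Pi$. Flowing it out by the commuting fields $\widetilde T$ and $\widetilde Z$ gives the image of a section $\sigma$ of $\pi$ near $x$, with $\sigma(\gamma(\lambda))=X_{\lambda}$. Set
$$u=-\rho\circ\sigma,\qquad\hat Z=J\circ\sigma.$$
Then $du(x)=-\nu$, and $Tu=\hat Zu=0$ near $x$, by \eqref{inv}. Where $u<0$, the section $\sigma$ takes values in $q^{-1}(\cG)$. By \eqref{germ} and local constancy, $\hat Z$ is there a Killing field commuting with $T$, with $\nabla\hat Z=B\circ\sigma$. By continuity, $\nabla\hat Z(x)=B(X)$.

It remains to check \eqref{conv} on the two vectors \eqref{two}. By \eqref{bend},
$$\nabla^{2}u(X,X)=(u\circ\gamma)''(0)=-2c<0.$$
Next, let $Y$ be the constant linear combination of $T$ and $\hat Z$ with $Y(x)=v$. Differentiating $Yu=0$ in the direction $e$ gives
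$$\nabla^{2}u(e,v)=-g(\nabla_{e}Y,\nabla u).$$
Both $e$ and $\nabla u(x)$ lie in $\Pi^{\perp}$, so the right side vanishes by \eqref{circ}. Consequently
$$\nabla^{2}u(X^{-},X^{-})=\nabla^{2}u(X,X)<0.$$
Thus $u$ is admissible at $x$. By Proposition \ref{ext}, the restriction of $\hat Z$ to $\{u<0\}$ extends to a Killing field near $x$. Its value at $x$ is $J(X)$, and so $x\in\cA$.
\end{proof}

On the boundary of the ergoregion $\pi$ is not a submersion, and a separate argument is needed.

\begin{lemma}\label{edge}
If $\gamma$ is accessible and $f(x)=0$, then $x\in\cA$.
\end{lemma}

\begin{proof}
Multiplying $T$ by a non-zero constant, we may assume $X=T(x)$. Use the description \eqref{chart}. By Lemma \ref{ends}, the frame can be chosen so that $\nabla f\equiv2c\,e_{1}$ modulo $T$ at $x$, with $c>0$. Choose $T$-invariant functions $y_{1},y_{2}$ vanishing at $x$, with
$$\nabla y_{1}=e_{2},\qquad\nabla y_{2}=T\qquad\text{at }x.$$
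Then $(f,y_{1},y_{2})$ are coordinates on $\cD/T$ near $x$, and $(y,\xi)$ are coordinates on $\cP/(\R\times\R_{+})$ near $X$. In these coordinates, $\pi(y,\xi)=(|\xi|^{2},y)$.

With the normalization \eqref{chart}, the spray induces a smooth vector field $\Xi'$ in the variables $(y,\xi)$, and $\Xi'\rho=0$. Applying the vector \eqref{chart} to the coordinate functions gives, on $\{y=0\}$,
$$\Xi'y_{1}=\xi_{2}+O(|\xi|^{2}),\qquad\Xi'y_{2}=O(|\xi|^{2}),\qquad\Xi'|\xi|^{2}=2c\,\xi_{1}+O(|\xi|^{2}).$$
The last equation shows that $\Xi'\xi=(c,0)$ at the origin. Now expand
$$\rho=a\cdot y+b\cdot\xi+Q(\xi)+O(|y|^{2}+|y||\xi|+|\xi|^{3}),$$
where $Q$ is a quadratic form. We claim there are a unit vector $\xi_{*}$ and constants $\delta,C>0$ such that
\begin{equation}\label{lower}
\rho(y,s\xi_{*})\geq a\cdot y+\delta s^{2}-C|y|^{2}
\end{equation}
for all small $y$ and small $s\geq0$.

If $b\neq0$, take $\xi_{*}=b/|b|$. Suppose $b=0$. Then $a\neq0$, and $\widetilde Z\rho=0$ gives
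$$a_{1}g(e_{2},J)+a_{2}g(T,J)=0.$$
Since $g(T,J)\neq0$ by \eqref{L}, it follows that $a_{1}\neq0$. The terms of $\Xi'\rho=0$ which are linear in $\xi$ give $a_{1}\xi_{2}+c\,\partial_{\xi_{1}}Q=0$. Hence
$$Q=-c^{-1}a_{1}\xi_{1}\xi_{2}+k\xi_{2}^{2}$$
for some constant $k$. This form is indefinite. Choose $\xi_{*}$ with $Q(\xi_{*})>0$. Estimating the term $O(|y|s)$ by Young's inequality then proves \eqref{lower}.

Set
$$u=C|y|^{2}-a\cdot y-\delta f.$$
At $x$ one has $Tu=0$ and $du(e_{1})=-2c\delta\neq0$, so $\nabla u$ is spacelike. The only null direction orthogonal to $T$ at $x$ is that of $T$ itself, and
$$\nabla^{2}u(T,T)=-du(\nabla_{T}T)=\tfrac12du(\nabla f)=-2c^{2}\delta<0.$$
Thus $u$ is admissible at $x$.

Let $O$ be the half $\{u<0\}$ of a small cube about $x$ in coordinates $(t,u,y_{1},y_{2})$. Points of $O$ with $f<0$ lie in $\cA$ by (F1). A point of $O$ with $f\geq0$ is the base point of a vector with coordinates $(y,\sqrt{f}\,\xi_{*})$. For this vector $\rho\geq-u>0$ by \eqref{lower}, so the point lies on a ray in $\cG$. Hence $O\subset\cA$.

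Let $X_{s}$ be a curve in $\cP$ with $X_{0}=X$ and coordinates $(0,s\xi_{*})$. For small $s>0$ it lies in $q^{-1}(\cG)$ and projects into $O$. By (F2), the germ $Z_{X_{s}}$ extends to a Killing field on $O$ commuting with $T$. By local constancy, this field does not depend on $s$. Proposition \ref{ext} extends it to a neighborhood of $x$. Its value at $x$ is $\lim_{s\to0}J(X_{s})=J(X)$, and so $x\in\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose $\cG\neq\cR$. By Lemma \ref{open}, $\cG$ has a boundary point. Near it, choose coordinates $B^{2}\times I^{3}$ in which the generators of $\Gamma$ are the last three coordinate fields. In this chart $\cG=\cG'\times I^{3}$, where $\cG'$ is open and $0\in\partial\cG'$.

We now use an interior ball, as in Bony's treatment of the maximum principle \cite{Bo}. Take a point of $\cG'$ close to $0$, and the largest open disc about it contained in $\cG'$. The boundary circle lies in $B^{2}$ and contains a point outside $\cG'$. A defining function of the disc satisfies \eqref{acce} there. This gives an accessible ray $\gamma\notin\cG$.

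Since $\Gamma$ is abelian and preserves $\cG$, every $\gamma^{\vartheta}$ is also accessible. By Lemmas \ref{inside} and \ref{edge}, all these rays lie in $\cA$. Thus $\gamma\in\cG$, a contradiction.

Hence $\cG=\cR$. Every point with $f\geq0$ lies on a ray, and so belongs to $\cA$. Together with (F1), this gives $\cA=\cD$. The last statement of the theorem follows from (F2).
\end{proof}

\section{Proof of Theorem \ref{t2}.}

We first state the classical uniqueness theorems in the form to be used. Following \cite{CC}, a stationary asymptotically flat space-time is {\it $I^{+}$-regular} if the following hold: $T$ is complete; the domain of outer communications is globally hyperbolic; and this domain contains a connected acausal spacelike hypersurface, whose closure is the union of a compact set and the asymptotically flat end, and whose boundary is a cross-section of the future event horizon.

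Consider a smooth $I^{+}$-regular vacuum space-time of dimension four, with connected non-degenerate horizon.

\begin{itemize}
\item[(U1)] If it is axisymmetric, that is, it has an isometric circle action commuting with $T$ and with non-empty axis, then its domain of outer communications is that of a Kerr metric with $|a|<m$. This is the Carter-Robinson theorem, as completed in \cite{CC}; see \cite[\S 3.2]{CCH}.
\item[(U2)] If $T$ is tangent to the generators of the horizon, then its domain of outer communications is that of a Schwarzschild metric. This combines the staticity theorem of \cite{SW} with static uniqueness; see \cite[\S 7]{CC} and \cite{CG}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $M'$ be obtained by gluing the tube $\cT$ of \eqref{tube} to $\cD$ along the collar $\cC$. It is a smooth vacuum space-time, on which $T$ is complete. The two null line bundles in $\cT$ form a bifurcate Killing horizon for $K$, which is therefore non-degenerate. Each of them is a closed null hypersurface separating $M'$, so future directed causal curves cross it in one direction only. Hence the domain of outer communications of $M'$ is $\cD$.

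Extend $\bar\Sigma$ slightly across $S$, and push it a small distance to the future near $S$. The part of the resulting hypersurface in $\cD$ is spacelike, and its boundary is a cross-section of the future horizon. It is closed in $\cD$ and separates $\cD$, so it is acausal. Thus $M'$ is $I^{+}$-regular.

If the collar is not rotating, (U2) applies. Suppose it is rotating. By (C), $\cD$ is simply connected, so Theorem \ref{t1} extends $Z=\Omega^{-1}(T-\kappa K)$ to a Killing field on $M'$ commuting with $T$.

We claim that $Z$ is complete. The tube $\cT$ is a union of periodic orbits, so any other orbit stays in $\cD\setminus\cC$. Since $Zf=0$, it also stays in a level set of $f$. By \eqref{mass}, every level set of $f$ in $\Sigma$ is bounded. The orbit therefore remains in a compact set modulo $T$. Since $[Z,T]=0$, it is complete.

The time $2\pi$ map of $Z$ is an isometry of the connected manifold $M'$ which is the identity on $\cT$. It is therefore the identity everywhere. The circle action has a non-empty axis, since it fixes the fibers of $\cT$ over the zeros of $T|_{S}$. (On such a fiber it acts by boosts, and a periodic group of boosts is trivial.) Hence $M'$ is axisymmetric, and (U1) completes the proof.
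\end{proof}

Finally we recall why the Kerr metrics satisfy the hypothesis, cf.~\cite{IK1}. Let $r$ now denote the Boyer-Lindquist radius, and put $\Delta=r^{2}-2mr+a^{2}$. In the usual separating parameter, a null geodesic with zero energy, angular momentum $L$ and Carter constant ${\mathcal K}$ satisfies
$$(r')^{2}=a^{2}L^{2}-{\mathcal K}\Delta,\qquad r''=-{\mathcal K}(r-m).$$
In the exterior one has ${\mathcal K}>0$, since ${\mathcal K}=0$ would force the tangent vector to vanish. If $|a|<m$, then $r-m>\sqrt{m^{2}-a^{2}}$ there. Thus $r''$ is bounded above by a negative constant, and no ray is trapped.

\begin{thebibliography}{99}

\bibitem{Al} S. Alexakis, Unique continuation for the vacuum Einstein equations, arXiv:0902.1131.

\bibitem{AIK1} S. Alexakis, A. D. Ionescu and S. Klainerman, Hawking's local rigidity theorem without analyticity, Geom. Funct. Anal. {\bf 20} (2010), 845--869.

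\bibitem{AIK2} S. Alexakis, A. D. Ionescu and S. Klainerman, Uniqueness of smooth stationary black holes in vacuum: small perturbations of the Kerr spaces, Comm. Math. Phys. {\bf 299} (2010), 89--127.

\bibitem{AIK3} S. Alexakis, A. D. Ionescu and S. Klainerman, Rigidity of stationary black holes with small angular momentum on the horizon, Duke Math. J. {\bf 163} (2014), 2603--2615.

\bibitem{An} M. T. Anderson, Unique continuation results for Ricci curvature and applications, arXiv preprint (2005, revised 2007).

\bibitem{BGL} S. Betel\'u, R. Gulliver and W. Littman, Boundary control of PDEs via curvature flows: the view from the boundary, II, Appl. Math. Optim. {\bf 46} (2002), 167--178.

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier {\bf 19} (1969), 277--304.

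\bibitem{Ca1} B. Carter, Killing horizons and orthogonally transitive groups in space-time, J. Math. Phys. {\bf 10} (1969), 70--81.

\bibitem{Ca2} B. Carter, Axisymmetric black hole has only two degrees of freedom, Phys. Rev. Lett. {\bf 26} (1971), 331--333.

\bibitem{Ch} P. T. Chru\'sciel, On rigidity of analytic black holes, Comm. Math. Phys. {\bf 189} (1997), 1--7.

\bibitem{CC} P. T. Chru\'sciel and J. L. Costa, On uniqueness of stationary vacuum black holes, Ast\'erisque {\bf 321} (2008), 195--265.

\bibitem{CCH} P. T. Chru\'sciel, J. L. Costa and M. Heusler, Stationary black holes: uniqueness and beyond, Living Rev. Relativ. {\bf 15} (2012), 7.

\bibitem{CD} P. T. Chru\'sciel and E. Delay, Unique continuation and extensions of Killing vectors at boundaries for stationary vacuum space-times, J. Geom. Phys. {\bf 61} (2011), 1249--1257.

\bibitem{CG} P. T. Chru\'sciel and G. J. Galloway, Uniqueness of static black holes without analyticity, Class. Quantum Grav. {\bf 27} (2010), 152001.

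\bibitem{De} E. Delay, Symmetry breaking Poincar\'e-Einstein metrics and non-extendable boundary Killing fields, arXiv:2611.30754.

\bibitem{H} S. W. Hawking, Black holes in general relativity, Comm. Math. Phys. {\bf 25} (1972), 152--166.

\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators IV, Springer, Berlin, 1985.

\bibitem{IK1} A. D. Ionescu and S. Klainerman, On the uniqueness of smooth, stationary black holes in vacuum, Invent. Math. {\bf 175} (2009), 35--102.

\bibitem{IK2} A. D. Ionescu and S. Klainerman, On the local extension of Killing vector-fields in Ricci flat manifolds, J. Amer. Math. Soc. {\bf 26} (2013), 563--593.

\bibitem{IK3} A. D. Ionescu and S. Klainerman, Rigidity results in general relativity: a review, Surveys in Differential Geometry {\bf 20} (2015), 123--156.

\bibitem{MzH} H. M\"uller zum Hagen, On the analyticity of stationary vacuum solutions of Einstein's equation, Proc. Cambridge Philos. Soc. {\bf 68} (1970), 199--201.

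\bibitem{No} K. Nomizu, On local and global existence of Killing vector fields, Ann. of Math. {\bf 72} (1960), 105--120.

\bibitem{Ro} D. C. Robinson, Uniqueness of the Kerr black hole, Phys. Rev. Lett. {\bf 34} (1975), 905--906.

\bibitem{SW} D. Sudarsky and R. M. Wald, Mass formulas for stationary Einstein-Yang-Mills black holes and a simple proof of two staticity theorems, Phys. Rev. D {\bf 47} (1993), R5209--R5213.

\bibitem{Wa} R. M. Wald, General Relativity, University of Chicago Press, Chicago, 1984.

\end{thebibliography}


\end{document}
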